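\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ef}{E_{\mathrm{free}}}
\newcommand{\ang}{\nabla_{\!\mathrm{ang}}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title[Universality of ODE blow up]{On the universality of ODE blow up for the critical NLW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L05, 35L71, 35B44}
\keywords{critical wave equation, type I blow up, blow up surface, square function, Morawetz estimate}

\begin{abstract}
We study singularities of the focussing energy critical wave equation on $\R^{d+1}$, $d\ge3$, with no assumption of symmetry, sign, size or blow up rate. We show that: (i) at almost every point where the blow up surface is spacelike, the solution is asymptotic, up to sign, to a Lorentz transform of the ODE solution; and (ii) at the first blow up time the free energy either stays bounded or tends to infinity, and weak continuation is possible exactly in the first case. Part (i) comes from a Fatou type theorem valid for every power and every dimension.
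\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the focussing wave equation
\begin{equation}\label{eq:main}
\Box u:=-u_{tt}+\triangle u=-|u|^{p-1}u
\end{equation}
for real valued $u$ on $\R^{d+1}$, mainly at the critical power $p=\frac{d+2}{d-2}$, $d\ge3$. Throughout we write
\[
q=p+1,\qquad \alpha=\frac2{p-1},\qquad \kappa=\big(\alpha(\alpha+1)\big)^{\frac1{p-1}}.
\]
The conserved energy
\[
E(u)=\Ef(u)(t)-\frac1q\int_{\R^d}|u|^q\,dx,\qquad
\Ef(u)(t)=\frac12\int_{\R^d}\big(u_t^2+|\nabla u|^2\big)\,dx,
\]
is indefinite, and solutions can break down. The basic examples are the ODE solution $\kappa(-t)^{-\alpha}$ and its Lorentz transforms
\[
U_b(t,x)=\kappa\Big(\frac{b\cdot x-t}{\sqrt{1-|b|^2}}\Big)^{-\alpha}
\quad\text{on}\quad H_b=\{t<b\cdot x\},\qquad |b|<1.
\]
A solution of the critical equation with maximal time $T_+<\infty$ is of \emph{type II} if its free energy stays bounded as $t\nearrow T_+$, and of \emph{type I} otherwise. By finite speed of propagation it extends to a maximal region $\{0\le t<T(x)\}$, where $T$ is $1$-Lipschitz. The graph of $T$ is the \emph{blow up surface}.

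Much is known about type II solutions. They exist \cite{KST}, and they split into solitons and a regular part, at all times in the radial case \cite{DKM,JL} and along a sequence of times for $d\le5$ in general \cite{DJKM}. Type I solutions are expected to be governed by the ODE \cite{BCT,DJKM}. This has been confirmed for data satisfying pointwise monotonicity conditions \cite{CF}, for solutions constructed from a prescribed spacelike surface \cite{KiLi,KaLi}, and for perturbations of ODE type solutions \cite{Do,Os,KaLi}. For arbitrary data, Merle and Zaag obtained the ODE rate at non-characteristic points when $p\le1+\frac4{d-1}$ \cite{MZ1}, and the profile when $d=1$ \cite{MZ2}; see the survey \cite{Za}. Their Lyapunov functional is not available for larger $p$, in particular at the critical power. Above $1+\frac4{d-1}$ the known upper bounds \cite{KSV,HZ} do not reach the ODE rate (see \cite{Ka} for the present state), and we know of no result that identifies the profile for general data.

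Krieger and Wong \cite{KW} approached type I blow up from another side. For radial solutions in $d=3$ they continued the evolution through type II singularities by discarding the solitons. They showed, for two families of data, that this process ends in finite time with unbounded free energy. They also pointed out that the known mechanisms of type I blow up all rest on a pointwise sign of $u_t$.

Our main result, Theorem \ref{thm:main}, says that on the spacelike part of the blow up surface the ODE is the only mechanism, up to a null set. For \emph{every} finite energy solution of the critical equation, and almost every $x$ with $|\nabla T(x)|<1$,
\[
\lambda^{\alpha}u\big(T(x)+\lambda t,\,x+\lambda y\big)\longrightarrow\pm U_{\nabla T(x)}(t,y)\qquad(\lambda\searrow0)
\]
strongly in $H^1_\loc\cap L^q_\loc$. No bound on the blow up rate and no regularity of $T$ is assumed. The result is deduced from Theorem \ref{thm:fatou}, which holds for all $p>1$ and $d\ge1$. Our second result, Theorem \ref{thm:dich}, concerns the time $T_+$. It shows that every type I solution satisfies $\Ef(u)(t)\to\infty$, as was proved for radial solutions in $d=3$ in \cite{DKM}. It also shows that a weak continuation in the spirit of \cite{KW} exists if and only if the blow up is of type II.

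Two limitations should be stated. Theorem \ref{thm:main} does not determine the profile at a prescribed point, such as a first singularity, and Remark \ref{rem:sharp} shows that exceptional points do occur. Nor do we prove that every type I solution has a spacelike part of positive measure.

For the main result we show that $v=\rho^\alpha u$, with $\rho$ a regularized distance to the surface, satisfies the Littlewood--Paley bound $\iint\rho|\nabla_{t,x}v|^2<\infty$. Over a plane this is a linear form of Levine's concavity argument \cite{Le}. To handle a Lipschitz surface we borrow tools from elliptic boundary value problems: the Dahlberg--Kenig--Stein change of variables, the integrations by parts used with it in \cite{KP}, and the area integral \cite[Chapter VII]{St}. The second result rests on a Morawetz identity outside a light cone. Related identities appear in \cite{Na,KM,DJKM}. The one used here is built on a divergence free vector field and does not see the sign of the nonlinearity.

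\section{Weak solutions and the maximal development}\label{sec:weak}

We write $\partial=(\partial_t,\nabla)$ and $|\partial u|^2=u_t^2+|\nabla u|^2$. Indices are raised with $g=\operatorname{diag}(-1,1,\dots,1)$, and $\langle\partial f,\partial u\rangle=\partial^\mu f\,\partial_\mu u$. Unless stated otherwise, implicit constants depend only on $d$ and $p$.

A \emph{weak solution} on an open set $\Omega\subset\R^{d+1}$ is a function $u\in H^1_\loc\cap L^q_\loc(\Omega)$ that solves \eqref{eq:main} in distributions. Testing against $\psi u$, with $\psi$ Lipschitz and compactly supported in $\Omega$, gives the virial identity
\begin{equation}\label{eq:virial}
\iint\psi\big(|u|^q+u_t^2-|\nabla u|^2\big)+u\big(\psi_tu_t-\nabla\psi\cdot\nabla u\big)=0.
\end{equation}
We call $u$ \emph{conservative} if moreover $\partial^\mu Q_{\mu\nu}=0$ in distributions, where
\[
Q_{\mu\nu}=\partial_\mu u\,\partial_\nu u-g_{\mu\nu}\Big(\frac12\langle\partial u,\partial u\rangle-\frac1q|u|^q\Big).
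\]
Both notions are invariant under Lorentz transformations and under the rescalings
\[
u_{z,\lambda}(\,\cdot\,)=\lambda^\alpha u(z+\lambda\,\cdot\,),\qquad z\in\R^{d+1},\ \lambda>0.
\]
The following bound on the amplitude will be used several times.

\begin{lem}\label{lem:amp}
Let $u\in H^1(U)$ be a weak solution on a bounded connected Lipschitz domain $U$. Let $\psi\ge0$ be a nonzero Lipschitz function compactly supported in $U$, and let $\rho$ satisfy $M^{-1}\le\rho\le M$ and $|\partial\rho|\le M$. Put $v=\rho^\alpha u$ and $D=\iint_U|\partial v|^2$, and let $\bar v$ be the mean of $v$ for a measure with density between $M^{-1}$ and $M$. Then
\[
\iint_U\big(|\partial u|^2+u^2+\psi|u|^q\big)\lesssim D+\bar v^2,\qquad \bar v^2\lesssim1+D.
\]
The constants also depend on upper bounds for $M$, $|U|$, $\|\psi\|_{W^{1,\infty}}$, $(\iint\psi)^{-1}$ and the Poincar\'e constant of $U$.
\end{lem}
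\begin{proof}
The first bound follows from Poincar\'e's inequality and \eqref{eq:virial}. By H\"older's inequality it gives
\[
\bar v^2\lesssim\iint\psi v^2+D\lesssim(D+\bar v^2)^{2/q}+D.
\]
Since $q>2$, the second bound follows.
\end{proof}

For the rest of this section $p=\frac{d+2}{d-2}$. We use the following standard facts; see \cite{KM} for $d\le5$ and \cite{BCLPZ} for $d\ge6$.
\begin{itemize}
\item[(A)] Data in $\dot H^1\times L^2$ launch a unique maximal solution such that $u[t]=(u(t),u_t(t))$ is continuous in $\dot H^1\times L^2$ and $u\in L^{2(d+1)/(d-2)}_{t,x}$ on compact time intervals. We call it a \emph{Shatah--Struwe solution}.
\item[(B)] If the data are small enough, the solution is global and $\Ef(u)(t)\lesssim\Ef(u)(0)$ for all $t$.
\item[(C)] Two such solutions whose data agree on a ball agree in its domain of dependence, as long as both exist.
\end{itemize}
Shatah--Struwe solutions are conservative. This is the usual local conservation law. It is obtained by mollifying in $x$, since the Strichartz bounds place $|u|^{p-1}u$ and $\partial u$ in dual spaces.

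A \emph{development} of data $u[0]$ is a function on a region $\{0\le t<T(x)\}$, with $T>0$ either $1$-Lipschitz or identically $+\infty$, that attains the data and coincides near each point with some Shatah--Struwe solution. By (C), two developments agree where both are defined. Their union is therefore again a development, the \emph{maximal} one (compare \cite{Al}). It is a conservative solution on $\{0<t<T(x)\}$.

\section{Formation of ODE singularities: general power}\label{sec:general}

In this section $d\ge1$ and $p>1$ are arbitrary. Let $\phi$ be a compactly supported function on $\R^d$ with Lipschitz constant at most $\eps$. Fix an even $\eta\in C_0^\infty(\R^d)$ of integral one, and set, for $s>0$,
\[
\Phi(s,x)=\int\eta(y)\phi(x-sy)\,dy,\qquad \beta=|\Phi_s|+s|\nabla^2_{s,x}\Phi|.
\]

\begin{lem}\label{lem:para}
We have $|\nabla_{s,x}\Phi|+\beta\lesssim\eps$ and $\iint\beta^2s^{-1}\,ds\,dx<\infty$. If $H\in W^{1,1}(\{s>0\})$ has bounded support and $H/s\in L^1$, then
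\begin{equation}\label{eq:para}
\Big|\iint H\,\nabla^2_{s,x}\Phi\,ds\,dx\Big|\lesssim\iint\beta\,|\nabla_{s,x}H|\,ds\,dx.
\end{equation}
\end{lem}
\begin{proof}
The function $\Phi_s$ and each entry of $s\nabla^2_{s,x}\Phi$ have the form $\int\theta(y)\cdot\nabla\phi(x-sy)\,dy$, with $\theta\in C_0^\infty$ of mean zero. For $\Phi_s$ we have $\theta=-y\eta$, and here we use that $\eta$ is even. The pointwise bounds follow, and the integral bound follows from Plancherel's theorem because $\nabla\phi\in L^2$.

Every second derivative of $\Phi$ is the divergence of a field of size $O(\beta)$:
\[
\Phi_{ss}=\partial_s(\Phi_s),\qquad\Phi_{sj}=\partial_j(\Phi_s),\qquad
\Phi_{ij}=\partial_s(s\Phi_{ij})-\partial_i(s\Phi_{sj}).
\]
Integration by parts gives \eqref{eq:para}. There is no term from $s=0$, since $H/s\in L^1$.
\end{proof}

For small $\eps$, the relation $t=\Phi(s,x)-s$ is a bi-Lipschitz change of variables from $\{s>0\}$ onto $\{t<\phi(x)\}$. Write $s=\rho(t,x)$ for its inverse. Then $\rho$ is smooth, $\rho\simeq\phi(x)-t$, and
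\begin{equation}\label{eq:mn}
m:=-\rho_t=\frac1{1-\Phi_s}=1+O(\eps),\qquad n:=\nabla\rho=m\nabla\Phi=O(\eps).
\end{equation}
Also $\rho|\partial m|+\rho|\partial n|\lesssim\beta$ and $dt\,dx=m^{-1}ds\,dx$. The next lemma is the key estimate.

\begin{lem}\label{lem:square}
There is $\eps_0=\eps_0(d,p)>0$ such that the following holds for $\eps\le\eps_0$. Let $u$ be a conservative solution on an open set containing
\[
\{0<t<\phi(x)\}\cup\{0<t=\phi(x)<4\}.
\]
Then $v=\rho^\alpha u$ satisfies
\[
\iint_{3<t<\phi(x)}\rho\,|\partial v|^2\,dx\,dt<\infty.
\]
\end{lem}
\begin{proof}
Replace $u$ by $u(t-\tau,x)$ with $0<\tau<\frac12$, and define $v$ accordingly. By lower semicontinuity it suffices to prove a bound independent of $\tau$. We write $O(1)$ for quantities that may depend on the original solution and on $\phi$, but not on $\tau$.

The shifted solution is defined near the compact set $\{1\le t\le\phi(x)\}$. Since $\rho^{2\alpha-1}$ is integrable in $t$, the one dimensional Sobolev inequality in $t$ shows that $v^2/\rho$, and hence $\rho|\partial v|^2$, is integrable on $\{2\le t<\phi(x)\}$. Let $Z$ be the part of this region where $t\le\frac72$ or $\rho\ge\frac14$. There the same argument is uniform in $\tau$:
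\begin{equation}\label{eq:Z}
\iint_Z\Big(|\partial u|^2+u^2+|u|^q+\rho|\partial v|^2+\frac{v^2}\rho\Big)=O(1).
\end{equation}
Fix a smooth $\zeta(t)\in[0,1]$ that vanishes for $t\le2$ and equals $1$ for $t\ge3$. By \eqref{eq:Z}, all terms below that contain $\zeta'$ are $O(1)$.

\emph{Step 1: the identity.} Put $k=2\alpha+1$. The functions $\zeta\rho^{k+1}$ and $\zeta\rho^km$, extended by zero above the graph of $\phi$, are Lipschitz and compactly supported. Testing the conservation law $\partial_tQ_{00}=\dv(u_t\nabla u)$ against the first gives
\[
\iint(k+1)\,\zeta\rho^k\Big[m\Big(\frac12|\partial u|^2-\frac1q|u|^q\Big)+u_t\,n\cdot\nabla u\Big]=O(1).
\]
Add $\alpha$ times \eqref{eq:virial} with $\psi=\zeta\rho^km$. As $k+1=\alpha q$, the terms in $|u|^q$ cancel. We obtain $\iint\zeta\mathcal K=O(1)$, where
\begin{align*}
\mathcal K={}&\rho^k\big[km\,u_t^2+m|\nabla u|^2+(k+1)u_t\,n\cdot\nabla u\big]\\
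&-\alpha k\rho^{k-1}m\,u\,(mu_t+n\cdot\nabla u)+\alpha\rho^ku\,(m_tu_t-\nabla m\cdot\nabla u).
\end{align*}
Now substitute
\[
\rho^\alpha u_t=v_t+\alpha m\,v/\rho,\qquad\rho^\alpha\nabla u=\nabla v-\alpha n\,v/\rho.
\]
The first line produces the term $\alpha^2km(m^2-|n|^2)v^2/\rho$, and the first term of the second line produces its negative. This cancellation is the reason for our choice of $k$. What remains is
\begin{equation}\label{eq:K}
\begin{aligned}
\mathcal K={}&\rho\big[km\,v_t^2+m|\nabla v|^2+(k+1)v_t\,n\cdot\nabla v\big]+Y^\mu\partial_\mu(v^2)\\
&+\alpha\rho\,v\,(m_tv_t-\nabla m\cdot\nabla v)+\alpha^2v^2(mm_t+n\cdot\nabla m),
\end{aligned}
\end{equation}
with $Y=\frac\alpha2\big(km^2-(k+1)|n|^2,\,-mn\big)$.

\emph{Step 2: the error terms.} By \eqref{eq:mn}, the first term in \eqref{eq:K} is at least $\frac12\rho|\partial v|^2$ when $\eps_0$ is small. The third is $O(\beta|v||\partial v|)$. We integrate the second by parts; there is no boundary term because $v^2/\rho$ is integrable. Together with the fourth it contributes
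\[
\iint\zeta Vv^2\,dx\,dt+O(1),\qquad V=-\partial_\mu Y^\mu+\alpha^2(mm_t+n\cdot\nabla m).
\]
By \eqref{eq:mn} and the chain rule, $V/m$ is a linear combination of second derivatives of $\Phi$, with coefficients that are smooth functions $F(\nabla_{s,x}\Phi)$. Pass to the variables $(s,x)$ and apply \eqref{eq:para} with $H=\zeta Fv^2$. This gives
\[
\Big|\iint\zeta Vv^2\Big|\lesssim\iint\zeta\Big(\frac{\beta^2v^2}\rho+\beta|v||\partial v|\Big)+O(1).
\]
By the Cauchy--Schwarz inequality we conclude that
\begin{equation}\label{eq:J}
\mathcal J:=\iint\zeta\rho|\partial v|^2\lesssim\iint\zeta\,\frac{\beta^2v^2}\rho+O(1).
\end{equation}

\emph{Step 3: the amplitude.} Partition $\{0<s<\frac14\}$ into Whitney boxes $I$, each the product of $(\ell,2\ell)$ with a dyadic cube of side $\ell\le\frac18$. Outside the boxes contained in $\{t\ge3\}$, the support of $\zeta$ lies in $Z$. On a box contained in $\{t\ge3\}$, let $\bar v_I$ be the mean of $v$ and put $D_I=\ell^{1-d}\iint_I|\partial v|^2$. After rescaling by $\ell$, Lemma \ref{lem:amp} and Poincar\'e's inequality apply with uniform constants and give
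\[
\bar v_I^2\lesssim1+D_I,\qquad\iint_I(v-\bar v_I)^2\lesssim\ell^{d+1}D_I.
\]
Since $\beta\lesssim\eps$, it follows that
\[
\iint_I\frac{\beta^2v^2}\rho\lesssim\iint_I\frac{\beta^2}\rho+\eps^2\ell^dD_I
\lesssim\iint_I\frac{\beta^2}\rho+\eps^2\iint_I\rho|\partial v|^2.
\]
Sum over $I$ and use Lemma \ref{lem:para}. Then \eqref{eq:J} becomes $\mathcal J\le C\eps^2\mathcal J+O(1)$. As $\mathcal J$ is finite for $\tau>0$, the lemma follows for small $\eps_0$.
\end{proof}

We can now describe the boundary behaviour of an arbitrary conservative solution.

\begin{thm}\label{thm:fatou}
Let $d\ge1$ and $p>1$. Let $T:\R^d\to(0,\infty)$ be $1$-Lipschitz, and let $u$ be a conservative solution on $\Omega=\{0<t<T(x)\}$. For almost every $x$ with $|\nabla T(x)|<1$ there is $\iota\in\{-1,0,1\}$ such that, with $z=(T(x),x)$ and $b=\nabla T(x)$,
\[
u_{z,\lambda}\longrightarrow\iota\,U_b\quad\text{in }H^1_\loc(H_b)\cap L^q_\loc(H_b)\quad\text{as }\lambda\searrow0.
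\]
\end{thm}
\begin{proof}
The function $U_b$ is $\kappa$ times the power $-\alpha$ of the Lorentzian distance to the tangent plane. So the conclusion at $z$ does not depend on the Lorentz frame.

\emph{Step 1: reduction to a flat graph.} Let $\Gamma$ be the graph of $T$. Consider a frame obtained by a boost with rational velocity, and a rational $r>0$. In that frame let
\[
K=\{-r<t<-\tfrac{\eps_0}2|x|\}.
\]
The set of $z\in\Gamma$ with $z+K\subset\Omega$ is closed. Every point at which $\Gamma$ has a spacelike tangent plane belongs to one of these countably many sets: choose the frame so that the plane has slope less than $\eps_0/2$, and take $r$ small. It therefore suffices to treat a compact subset $G$ of one such set, on which $t$ varies by at most $r/8$. We must prove the conclusion at almost every point of $G$, for $d$-dimensional Hausdorff measure, at which $\Gamma$ has a tangent plane.

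We work in the chosen frame. After scaling and translating, $r=8$ and $G\subset\{4\le t\le5\}$. Define
\[
\phi(x)=\max_{(t',x')\in G}\big(t'-\eps_0|x-x'|\big)_+.
\]
No point of $G$ lies in $G+K\subset\Omega$, so $G$ is contained in the graph of $\phi$. Every point of $\{0<t\le\phi(x)\}\setminus G$ lies in $G+K$. Hence Lemma \ref{lem:square} applies. By Fubini's theorem, for almost every $x_0$ and every integer $A$,
\begin{equation}\label{eq:area}
\iint_{3<t<\phi(x),\ |x-x_0|<A\rho}\rho^{1-d}|\partial v|^2\,dx\,dt<\infty.
\end{equation}
Let $z=(\phi(x_0),x_0)\in G$ be a point where \eqref{eq:area} holds, $\phi$ is differentiable and $\Gamma$ has a tangent plane. Put $b=\nabla\phi(x_0)$. Near $z$ the region below the graph of $\phi$ lies in $\Omega$, so the two tangent planes coincide.

\emph{Step 2: the limit.} Put $\rho_\lambda=\lambda^{-1}\rho(z+\lambda\,\cdot\,)$ and
\[
v_\lambda=v(z+\lambda\,\cdot\,)=\rho_\lambda^\alpha\,u_{z,\lambda}.
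\]
The rescalings of $\phi$ at $x_0$ converge locally uniformly to $b\cdot x$. Those of $\Phi$ therefore converge to $b\cdot x$ in $C^\infty_\loc(\{s>0\})$, and so $\rho_\lambda\to b\cdot x-t$ in $C^1_\loc(H_b)$. On a compact subset of $H_b$, the integral of $|\partial v_\lambda|^2$ is bounded by a constant times the part of \eqref{eq:area} where $\rho\simeq\lambda$, for a suitable $A$. Thus $\partial v_\lambda\to0$ in $L^2_\loc(H_b)$.

Let $c_\lambda$ be the mean of $v_\lambda$ over a fixed ball compactly contained in $H_b$. It is continuous in $\lambda$, and it stays bounded by Lemma \ref{lem:amp}. By Poincar\'e's inequality, $v_\lambda-c_\lambda\to0$ in $H^1_\loc(H_b)$. If $c_\lambda\to c$ along a sequence, then along this sequence
\[
u_{z,\lambda}\to U:=c\,(b\cdot x-t)^{-\alpha}\quad\text{in }H^1_\loc(H_b).
\]
By \eqref{eq:virial} the sequence is bounded in $L^q_\loc$, so it converges in $L^p_\loc$. Hence $U$ solves \eqref{eq:main}, which means $U\in\{0,\pm U_b\}$. The cluster set of $c_\lambda$ as $\lambda\searrow0$ is thus finite. It is also connected, so it is a single point.

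Finally, \eqref{eq:virial} for $u_{z,\lambda}$ and for $U$ shows that $\iint\psi|u_{z,\lambda}|^q\to\iint\psi|U|^q$ for all $\psi\in C_0^\infty(H_b)$. The convergence is therefore strong in $L^q_\loc$.
\end{proof}

\section{Formation of ODE singularities: critical power}\label{sec:critical}

From now on $d\ge3$ and $p=\frac{d+2}{d-2}$, so that $\alpha=\frac{d-2}2$ and $\alpha q=d$. Theorem \ref{thm:fatou} has to allow $\iota=0$, because its domain need not be maximal. On the blow up surface this case disappears.

\begin{thm}\label{thm:main}
Let $u$ be the maximal development of arbitrary data in $\dot H^1\times L^2$, defined on $\{0\le t<T(x)\}$ with $T$ finite. For almost every $x$ with $|\nabla T(x)|<1$ there is $\iota\in\{-1,1\}$ such that
\[
\lambda^{\frac{d-2}2}u\big(T(x)+\lambda t,\,x+\lambda y\big)\longrightarrow\iota\,U_{\nabla T(x)}(t,y)\qquad(\lambda\searrow0)
\]
strongly in $H^1_\loc\cap L^q_\loc$ of the half space $\{t<\nabla T(x)\cdot y\}$.
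\end{thm}
\begin{proof}
By Theorem \ref{thm:fatou}, it suffices to exclude that $u_{z,\lambda}\to0$ in $H^1_\loc(H_b)$ at a point $z$ where the surface has a tangent plane of slope $b$, $|b|<1$. Suppose that this happens. Choose $1<a_1<a_2<a_3$ with $a_3|b|<1$. The cylinder $[-a_1,-1]\times\{|y|\le a_3\}$ is a compact subset of $H_b$. So for small $\lambda$ there is a time $s\in[-a_1,-1]$ at which $u_{z,\lambda}[s]$ is as small as we like in $H^1\times L^2(\{|y|<a_3\})$.

Multiply these data by a cutoff equal to $1$ on $\{|y|\le a_2\}$ and supported in $\{|y|<a_3\}$. By (B) they launch a global solution $w$. By (C), $w=u_{z,\lambda}$ on the part of the cone
\[
\mathcal C=\{s\le t<s+a_2-|y|\}
\]
where $u_{z,\lambda}$ is defined.

Let $T_\lambda$ describe the rescaled surface. It is $1$-Lipschitz and exceeds $s$ on $\{|y|\le a_2\}$. Hence every point with $T_\lambda(y)\le t<s+a_2-|y|$ is interior to $\mathcal C$. Gluing $w$ to $u_{z,\lambda}$ thus gives a development below the graph of $\max(T_\lambda,\,s+a_2-|y|)$. Since $s+a_2>0=T_\lambda(0)$, this contradicts maximality.
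\end{proof}

The slab $-2\le t\le-1$ of the closed backward light cone is a compact subset of $H_b$. So the theorem includes the exact ODE rate in the backward cone of almost every spacelike point. Its proof applies equally to energy subcritical powers, with the local theory in $H^1\times L^2$ in place of (A)--(C). For supercritical powers we cannot exclude $\iota=0$.

\begin{rem}\label{rem:sharp}
The conclusion can fail at individual non-characteristic points. For $t<0$ and $y=x/|t|$, the function $u=|t|^{-\alpha}w(y)$ solves \eqref{eq:main} exactly when
\[
-(\delta^{ij}-y^iy^j)\partial_i\partial_jw+d\,y\cdot\nabla w+\tfrac{d(d-2)}4w=|w|^{p-1}w.
\]
In the chart $y\mapsto(y,\sqrt{1-|y|^2})$ this is the Yamabe equation on a hemisphere of $S^d$. For $d=3$, Ding \cite{Di} found sign changing solutions on $S^3$ invariant under $O(2)\times O(2)$. They are real analytic and even across the equator, so $w$ extends analytically to some ball $|y|<1+\delta$. Truncating the data at $t=-1$ gives a finite energy solution with a non-characteristic singularity at the origin, whose profile changes sign.
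\end{rem}

\section{Type I singularities: the first blow up time}\label{sec:first}

It is convenient to measure the size of a solution by
\[
N(t)=\int_{\R^d}\big(|\partial u|^2+|u|^q\big)(t,x)\,dx.
\]
By Sobolev's inequality, $\Ef\le N\lesssim\Ef+\Ef^{q/2}$.

Take a centre $z\in\R^{d+1}$ and translate it to the origin. Put $r=|x|$ and, for $r>|t|$,
\[
\sigma=\sqrt{r^2-t^2},\qquad L=r\partial_t+t\partial_r,\qquad S=t\partial_t+r\partial_r,\qquad\Lambda=S+\alpha.
\]
With $\ang$ the angular part of $\nabla$, define
\[
\mathfrak D_z=\frac{\sigma^{d-3}}{r^d}\Big[(Lu)^2+(\Lambda u)^2+\sigma^2|\ang u|^2\Big]\quad\text{for }r>|t|,
\]
and $\mathfrak D_z=0$ elsewhere.

\begin{lem}\label{lem:mor}
Let $u$ be a weak solution on $I\times\R^d$, with $I$ a bounded open interval. Assume that $N\in L^1(I)$ and that $P_\nu=\partial^\mu Q_{\mu\nu}$ are finite measures. Let $u$ be a Shatah--Struwe solution near the time of $z$. Then for every Lipschitz $\zeta(t)\in[0,1]$ compactly supported in $I$,
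\[
\iint\zeta\,\mathfrak D_z\lesssim\int_I|\zeta'|N\,dt+\|P\|,
\]
where $\|P\|$ is the total variation.
\end{lem}
\begin{proof}
Let $\xi=t/r$. Put $h=\sigma^{d-1}r^{-d}$ and $\gamma=h/\sigma^2$ for $r>|t|$, and $h=\gamma=0$ elsewhere. Define
\[
X=A(\xi)\,\partial_t+hS,\qquad A(\xi)=-d\int_0^\xi(1-\xi'^2)_+^{\frac{d-1}2}\,d\xi'.
\]
This field is bounded, and locally Lipschitz away from the origin. We have $\partial_tA=-dh$, $\partial_rA=d\xi h$ and $Sh=-h$. In particular $\dv X=-dh+dh=0$. For $r>|t|$ one checks that
\begin{gather*}
\sigma^2u_t=rLu-tSu,\qquad\sigma^2u_r=rSu-tLu,\\
\sigma^2\langle\partial u,\partial u\rangle=(Su)^2-(Lu)^2+\sigma^2|\ang u|^2,\\
\langle\partial A,\partial u\rangle=\frac{dh}r\,Lu,\qquad\langle\partial h,\partial u\rangle=\gamma\,(d\xi Lu-Su).
\end{gather*}
Since $X$ is divergence free, the nonlinearity drops out of its bulk term:
\begin{align*}
Q_{\mu\nu}\partial^\mu X^\nu&=\langle\partial A,\partial u\rangle u_t+h\langle\partial u,\partial u\rangle+\langle\partial h,\partial u\rangle Su\\
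&=\gamma\big[(d-1)(Lu)^2+\sigma^2|\ang u|^2\big].
\end{align*}

To control $\Lambda u$ as well, we use three more identities:
\begin{align*}
Q_{\mu\nu}\partial^\mu(hx^\nu)&=\langle\partial h,\partial u\rangle Su-\alpha h\big(\langle\partial u,\partial u\rangle-|u|^q\big),\\
\partial^\mu(hu\,\partial_\mu u)&=u\langle\partial h,\partial u\rangle+h\big(\langle\partial u,\partial u\rangle-|u|^q\big),\\
\partial^\mu(\gamma u^2x_\mu)&=2\gamma\,u\,\Lambda u.
\end{align*}
The first uses $\alpha q=d$, and the second is \eqref{eq:virial}. The third holds in distributions because $\gamma$ is homogeneous of degree $-3$. Set
\[
J_\mu=Q_{\mu\nu}X^\nu-\frac1d\Big(hQ_{\mu\nu}x^\nu+\alpha hu\,\partial_\mu u-\frac\alpha2\gamma u^2x_\mu\Big).
\]
Away from the origin we obtain
\begin{multline*}
\partial^\mu J_\mu=\gamma\Big[(d-1)(Lu)^2+\frac1d(\Lambda u)^2-\xi\,Lu\,\Lambda u+\sigma^2|\ang u|^2\Big]\\
+P_\nu\Big(X^\nu-\frac hdx^\nu\Big).
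\end{multline*}
As $|\xi Lu\,\Lambda u|\le\frac d2(Lu)^2+\frac1{2d}(\Lambda u)^2$, the first term is at least $\frac1{2d}\mathfrak D_z$. The coefficients of $P$ are bounded. Moreover $|J|\lesssim|\partial u|^2+|u|^q+u^2/r^2$, so $\int|J|\,dx\lesssim N(t)$ by Hardy's inequality.

Test the identity against $\zeta$ times cutoffs that remove $r\ge R$ and a ball of radius $\delta$ about the origin. The first cutoff costs $O(R^{-1}\int_IN)$. The second costs $o(1)$ as $\delta\to0$, because the majorant of $|J|$ is continuous in $t$ with values in $L^1$ near $t=0$. Letting $R\to\infty$ and $\delta\to0$ proves the lemma.
\end{proof}

The function $\mathfrak D_z$ vanishes for all multiples of $\sigma^{-\alpha}$, so it does not directly bound $u$. The next lemma removes this degeneracy. Below, sums over $R$ run over powers of $2$, and
\[
A_R(x)=\{y:\ 3R\le|y-x|<6R\}.
\]

\begin{lem}\label{lem:annuli}
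Let $u$ be a Shatah--Struwe solution on $[0,10]$, and let $B\ge1$. Assume that $N(10)\le B$ and that $\iint_{0<t<10}\mathfrak D_{(0,x)}\le B$ for every $x$. Then the measure $\mathfrak m=(|\partial u|^2+|u|^q)(0,y)\,dy$ satisfies
\[
\sum_R\min\big(1,\mathfrak m(A_R(x))\big)\lesssim B^2\qquad\text{for every }x.
\]
\end{lem}
\begin{proof}
Take $x=0$. Put $t=\sigma\sinh\theta$, $r=\sigma\cosh\theta$ and $v=\sigma^\alpha u$. With $\omega\in S^{d-1}$ and $d\nu=\sigma^{-1}d\sigma\,d\theta\,d\omega$,
\[
\mathfrak D_0\,dx\,dt=\Big[v_\theta^2+(\sigma v_\sigma)^2+\frac{|\nabla_\omega v|^2}{\cosh^2\theta}\Big]\frac{d\nu}{\cosh\theta}.
\]
For $R\le1$ let $\Omega_R=\{R<\sigma<8R,\ 0<\theta<1\}$, which lies in $\{0<t<10\}$. Let $\bar v_R$ be the $\nu$-mean of $v$ on $\Omega_R$, and put
\[
G_R=\frac1R\iint_{\Omega_R}\Big(|\partial u|^2+\frac{u^2}{R^2}\Big),\qquad
D_R=\iint_{R<\sigma<8R,\ 0<t<10}\mathfrak D_0.
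\]
Then $\sum_RD_R\le3B$.

\emph{Step 1: a single scale.} Rescale to $R=1$ and fix a nonzero $0\le\psi\in C_0^\infty(\Omega_1)$. Lemma \ref{lem:amp} gives
\[
G_R+\iint\psi|u|^q\lesssim D_R+\bar v_R^2\lesssim1+D_R.
\]
Next test \eqref{eq:main} against $\psi$ and write $u=\bar v_R\sigma^{-\alpha}+(v-\bar v_R)\sigma^{-\alpha}$. Since $\Box\sigma^{-\alpha}=-\alpha(\alpha+1)\sigma^{-\alpha-2}$ has a strict sign,
\[
|\bar v_R|\lesssim D_R^{1/2}+\iint\psi|u|^p\lesssim D_R^{1/2}+(D_R+\bar v_R^2)^{p/q}.
\]
Here $2p/q>1$. So there is $\delta_0>0$ such that $\bar v_R^2\lesssim D_R$ whenever $|\bar v_R|\le\delta_0$ and $D_R\le1$. Combining the two estimates,
\begin{equation}\label{eq:G}
G_R\lesssim D_R+\mathbf 1_{\{|\bar v_R|>\delta_0\}}.
\end{equation}
In particular $G_R\lesssim B$, and this holds for all real $R\le1$. The set $\Omega_R$ contains $(0,R)\times B(y,R)$ when $|y|=4R$. Since the centre $x$ is arbitrary, we get
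\begin{equation}\label{eq:box}
\int_0^R\!\!\int_{B(y,R)}\Big(|\partial u|^2+\frac{u^2}{R^2}\Big)\lesssim BR\qquad\text{for all }y\in\R^d,\ R\le1.
\end{equation}

\emph{Step 2: few scales have $|\bar v_R|>\delta_0$.} Let $\lambda\ge1$, and suppose that $R':=22\lambda R\le1$. The set
\[
\Omega'=\{R<\sigma<8R,\ \log\lambda<\theta<1+\log\lambda\}
\]
lies in $(0,R')\times B(0,R')$. Integrating $v_\theta$ from $\Omega_R$ to $\Omega'$ and using the Cauchy--Schwarz inequality gives
\[
\bar v_R^2\lesssim\lambda D_R+\int_{\Omega'}v^2\,d\nu\lesssim\lambda D_R+\frac1{\lambda^{d-1}R^3}\iint_{\Omega'}u^2\,dx\,dt.
\]
On $\Omega'$ we have $r\simeq R'$ and $0<r-t<8R/\lambda$. The trace inequality on the spheres $|x|=r$, together with \eqref{eq:box} at scale $R'$, therefore yields
\[
\iint_{\Omega'}u^2\lesssim\frac R\lambda\cdot R'\cdot BR'\simeq B\lambda R^3.
\]
As $d\ge3$, we obtain $\bar v_R^2\le C\lambda D_R+CB/\lambda$. Choose $\lambda=2CB/\delta_0^2$, which we may assume is at least $1$. Then $|\bar v_R|>\delta_0$ forces $D_R\gtrsim1/B$ or $R>(22\lambda)^{-1}$. There are $O(B^2)$ such scales $R\le1$, so \eqref{eq:G} gives
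\begin{equation}\label{eq:sumG}
\sum_{R\le1}G_R\lesssim B^2.
\end{equation}

\emph{Step 3: return to $t=0$.} For every $y$, every $R>0$ and $0\le s\le\min(R/3,10)$,
\begin{equation}\label{eq:small}
\min\big(1,\mathfrak m(B(y,R/3))\big)\lesssim\int_{B(y,R)}\Big(|\partial u|^2+\frac{u^2}{R^2}\Big)(s,x)\,dx.
\end{equation}
This is trivial unless the right side is small. If it is small, cut off $u[s]$ outside $B(y,2R/3)$ and apply (B) and (C).

Cover $A_R(0)$ by $O(1)$ balls $B(y,R/3)$ with $y\in A_R(0)$. For $R\le1$ the cylinders $(0,R/3)\times B(y,R)$ lie in $\Omega_R$. Averaging \eqref{eq:small} in $s$ gives $\min(1,\mathfrak m(A_R(0)))\lesssim G_R$, and we sum using \eqref{eq:sumG}. For $R\ge32$ we take $s=10$; by Hardy's inequality these scales contribute $O(N(10))$ in total. The four remaining scales contribute at most $4$.
\end{proof}

\begin{lem}\label{lem:measure}
There is $M=M(d)\ge2$ with the following property. If $\mathfrak m$ is a finite, absolutely continuous measure on $\R^d$ of mass at least $M^j$, with $j\ge0$ an integer, then
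\[
\sum_R\min\big(1,\mathfrak m(A_R(x))\big)\ge j\qquad\text{for some }x\in\operatorname{supp}\mathfrak m.
\]
\end{lem}
\begin{proof}
Choose $M$ so that a ball of radius $6$ is covered by $M/2$ closed unit balls. We use induction on $j$, the case $j=0$ being trivial. Let $\mathfrak m$ have mass $a\ge M^j$ with $j\ge1$. By absolute continuity there is a dyadic $R_0$ with
\[
\sup_y\mathfrak m(B(y,3R_0))\le\frac a2<\sup_y\mathfrak m(B(y,6R_0)).
\]
Some closed ball $B'$ of radius $R_0$ then has mass at least $a/M$. Applying the inductive hypothesis to the restriction of $\mathfrak m$ to $B'$ gives a point $x\in B'\cap\operatorname{supp}\mathfrak m$. Only annuli $A_R(x)$ with $R<R_0$ meet $B'$, so these contribute at least $j-1$. The annuli with $R\ge R_0$ cover the complement of $B(x,3R_0)$, which has mass at least $a/2\ge1$. They contribute at least $1$.
\end{proof}

\begin{thm}\label{thm:dich}
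Let $u$ be a Shatah--Struwe solution with $T_+<\infty$. The following are equivalent:
\begin{itemize}
\item[(a)] $\liminf_{t\nearrow T_+}\Ef(u)(t)<\infty$;
\item[(b)] $u$ is of type II;
\item[(c)] for some $T'>T_+$, $u$ extends to a weak solution on $(0,T')\times\R^d$ such that $N\in L^1(0,T')$ and $\partial^\mu Q_{\mu\nu}$ are finite measures.
\end{itemize}
In particular, every type I solution satisfies $\Ef(u)(t)\to\infty$ as $t\nearrow T_+$.
\end{thm}
\begin{proof}
Assume (a) or (c). We claim that there is $B\ge\max(1,N(0))$ such that
\begin{equation}\label{eq:B}
\iint_{0<t<t_0}\mathfrak D_{(t_0,x)}\le B\qquad\text{for all }t_0\in(0,T_+),\ x\in\R^d.
\end{equation}
In case (a), take times $t_j\nearrow T_+$ along which $N$ is bounded. Apply Lemma \ref{lem:mor} on $(0,t_j)$ with $t_j>t_0$ and $P=0$, and let $\zeta$ tend to the indicator function of this interval. The right side tends to $N(0)+N(t_j)$. In case (c), apply the lemma on $(0,T')$ with a cutoff that rises to $1$ arbitrarily close to $t=0$, and falls to $0$ on a fixed subinterval of $(T_+,T')$. In both cases \eqref{eq:B} follows.

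Now reverse time and rescale, so that the times $t_0$ and $0$ become $0$ and $10$. This changes neither $N$ nor the integral in \eqref{eq:B}. Lemmas \ref{lem:annuli} and \ref{lem:measure} then give
\[
N(t_0)\le e^{CB^2}\qquad\text{for all }t_0\in(0,T_+),
\]
which is (b).

Clearly (b) implies (a). To see that it implies (c), note that $u_t$ is bounded in $L^2$ and $u_{tt}$ in $\dot H^{-1}$. So $u[t]$ has a weak limit in $\dot H^1\times L^2$ as $t\nearrow T_+$. Continue $u$ for a short time by the Shatah--Struwe solution with this limit as data at $T_+$. The Cauchy data of the resulting function are weakly continuous, so it is a weak solution, and $N$ is bounded. It is conservative on either side of $T_+$. Hence for a test function $\varphi$, the integral $\iint Q_{\mu\nu}\partial^\mu\varphi$ reduces to two boundary terms at $T_+$, each bounded by $C\|\varphi\|_\infty\sup N$. Thus $\partial^\mu Q_{\mu\nu}$ is a finite measure.
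\end{proof}

\begin{rem}
For radial solutions in $d=3$, the continuation constructed in the last paragraph is the canonical weak evolution of \cite{KW}, because the concentrating solitons tend weakly to zero. That evolution stops at a type I time by definition. Theorem \ref{thm:dich} shows that no evolution in the class (c), radial or not, can pass such a time.
\end{rem}

\end{document}
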